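# Bohr–Sommerfeld rules and Weyl asymptotics for the resonances of convex analytic obstacles in $\mathbf R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Dirichlet resonances of a strictly convex analytic obstacle in $\mathbf R^3$, in regions $\operatorname{Im}\lambda\ge -C(\operatorname{Re}\lambda)^{1/3}$. When Diophantine tori of the boundary geodesic flow separate the long time averages of the curvature, we get complete asymptotic expansions for all resonances near the corresponding cubic curves, and a Weyl law for the number of resonances above these curves. No symmetry, integrability or pinching is assumed. In particular, for small analytic deformations of the ball with non-constant even part, all but an arbitrarily small fraction of the resonances in each of the first bands are determined modulo $O(|\lambda|^{-\infty})$.

## 1. Introduction

This paper has its origin in [Sj03], where J. Sjöstrand extended the Bohr–Sommerfeld rules of [MeSj] to analytic operators $P+i\epsilon Q$ in dimension 2 with periodic unperturbed flow. There and in [HiSj04], the resonances of strictly convex obstacles in $\mathbf R^3$ are named as a long term aim of the theory. The boundary of such an obstacle is a surface. The resonances closest to the real axis should behave like eigenvalues of the Laplacian on this surface, with a non-selfadjoint perturbation of strength $\epsilon=h^{2/3}$ given by the curvature. In the present work we carry out this application.

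Early results on convex obstacles are due to Babich–Grigoreva [BaGr] and, in the plane, to Filippov–Zayaev [FiZa]. A cubic resonance free region was obtained by Bardos–Lebeau–Rauch [BLR] for analytic obstacles and by Hargé–Lebeau [HaLe] for smooth ones. In the analytic case, Sjöstrand [Sj96] gave dynamical upper bounds on the number of resonances near the edge of that region. Under a pinching condition on the curvature, Sjöstrand–Zworski [SZ99] showed that the resonances split into bands and found the asymptotic number in each band; see Jin [Ji] for other boundary conditions. As far as we know, no earlier work locates individual high frequency resonances of a convex obstacle in $\mathbf R^3$ without symmetry, or gives the asymptotic distribution of their imaginary parts inside a band.

For scalar analytic operators in dimension 2, the eigenvalues attached to Diophantine tori were determined by Hitrik–Sjöstrand–Vũ Ngọc [HSV], and a Weyl law between two such tori was proved for integrable flows in [HiSj12]. These works are our models. They cannot be applied directly, since the boundary reduction of [SZ99] is a $C^\infty$ construction, while averaging requires weights of size $\exp O(h^{-1/3})$. Moreover, several bands may overlap.

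Let $\mathcal O\subset\mathbf R^3$ be a compact convex obstacle with real-analytic boundary $Y$, of area $|Y|$. Assume that the second fundamental form $Q$ is positive definite, and view it as a function on $T^*Y$. Put $p=|\xi|^2$. On $S^*Y=p^{-1}(1)$, let $X$ be the generator of the geodesic flow and $m$ the Liouville probability measure. Put
$$a=Q^{2/3}|_{S^*Y},$$
and let $a_\infty$ be the Birkhoff average of $a$. Let $0<\zeta_1<\zeta_2<\dots$ be the zeros of $\mathrm{Ai}(-\zeta)$, and put $\omega=e^{-2\pi i/3}$.

The resonances are the poles in $\operatorname{Im}\lambda<0$ of the continuation of the exterior Dirichlet resolvent $(-\Delta-\lambda^2)^{-1}$, counted with multiplicity. For $\operatorname{Re}\lambda\geq1$ we define the *level* of $\lambda$ by
$$\ell(\lambda)=\frac{-\operatorname{Im}\lambda}{c_0(\operatorname{Re}\lambda)^{1/3}},\qquad c_0=2^{-4/3}\sqrt3. \tag{1.1}$$
For the unit ball, the levels accumulate at the $\zeta_j$.

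A *Diophantine torus* is the image of a smooth embedding $\mathbf T^2\to S^*Y$ which takes a constant vector field $\Omega\cdot\partial_\theta$ to $X$, where $|k\cdot\Omega|\ge C^{-1}|k|^{-N_0}$ for $0\ne k\in\mathbf Z^2$. We call $c\in\mathbf R$ a *barrier value* if there is a real $g\in C^\infty(S^*Y)$ such that
$$\begin{gathered}c\text{ is a regular value of }a-Xg,\text{ and}\\ \{a-Xg=c\}\text{ is a finite, possibly empty, union of Diophantine tori.}\end{gathered}\tag{1.2}$$
We call a level $F>0$ *admissible* if
$$F/\zeta_j\text{ is a barrier value for every }j. \tag{1.3}$$
Values outside the range of $a$ are barrier values with $g=0$, so (1.3) concerns finitely many $j$.

A bounded set of admissible levels is called *uniform* if the data can be chosen with common bounds. This means common Diophantine constants, $C^\infty$ bounds on $g$ and on the embeddings, Lipschitz bounds on the inverses of the embeddings, and a positive lower bound on $|a-Xg-c|+|d(a-Xg)|$. Our estimates depend only on such bounds, so they are uniform on such sets.

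Let $F$ be admissible, and let $\Lambda_\nu$ be the corresponding tori, with $\Lambda_\nu$ belonging to the value $F/\zeta_{j(\nu)}$. Our first aim is to determine all resonances in the region
$$\operatorname{Re}\lambda\ge r_0,\qquad |\ell(\lambda)-F|\le(\operatorname{Re}\lambda)^{-\delta}, \tag{1.4}$$
where $\delta>0$ is arbitrarily small. **Theorem 5.3** says that, with multiplicities and modulo $O(|\lambda|^{-\infty})$, they are the numbers
$$\lambda_\nu(k)\sim K_\nu(k)+2^{-1/3}\omega\,\zeta_{j(\nu)}\,a_\nu(k)K_\nu(k)^{1/3}+\sum_{l\ge4}c_{\nu,l}(k)K_\nu(k)^{1-l/3},\qquad k\in\mathbf Z^2+\frac{\mu_\nu}4 . \tag{1.5}$$
Here $K_\nu$ is the Birkhoff normal form of $|\xi|$ at $\Lambda_\nu$, homogeneous of degree 1. The functions $a_\nu$ and $c_{\nu,l}$ are homogeneous of degree 0, $a_\nu$ is the torus average of $a$, and $\mu_\nu\in\mathbf Z^2$ is a Maslov index.

Our second aim is to count the resonances above an admissible level. **Theorem 6.1** gives
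$$\#\{\lambda;\ 1\le\operatorname{Re}\lambda\le r,\ \ell(\lambda)\le F\}=\frac{|Y|\,r^2}{4\pi}\Big(\sum_j m\{\zeta_ja_\infty\le F\}+o(1)\Big),\qquad r\to\infty. \tag{1.6}$$

The hypothesis holds on open sets of obstacles. **Theorem 7.1** shows that for small deformations of the ball with non-constant even part, (1.5) describes a proportion arbitrarily close to 1 of each of the first bands. We also obtain (1.6) for every $F$, for a class of obstacles of revolution of arbitrary elongation. Resonances at levels in the gaps between the tori are counted by (1.6), but we do not locate them individually.

We use the complex scaling of [SZ95], the idea of averaging by exponential weights from [Sj96, Sj03, HSV], and the formal constructions near tori of [CdV, HSV]. The counting argument uses an absorbing perturbation as in [MaMa] and subharmonicity as in [HaSj]. Two points make the proof short. The weights are handled by Bernstein's inequality, with no FBI transform. Further, the weighted operator is almost normal, which makes second microlocalization unnecessary.

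The paper is organized as follows.

In Section 2 we construct one weight function which serves for all bands.

In Section 3 we perform the complex scaling and conjugate by the weight.

In Section 4 we construct formal resonances.

In Section 5 we show by means of a Grushin problem that they give all resonances in (1.4).

In Section 6 we prove (1.6).

In Section 7 we verify the hypothesis for deformations of the ball and for obstacles of revolution.

## 2. Geometric reductions

Fix an admissible level $F$. For each $j$ there is a function $g_j$ such that $F$ is a regular value of $\zeta_ja-Xg_j$, with level set $\bigcup_{j(\nu)=j}\Lambda_\nu$. We first show that the $g_j$ can be taken equal.

Put $X'=a^{-1}X$, $\varphi=F/a$ and $\varphi_j=\varphi+X'g_j$, so that
$$\zeta_ja-Xg_j-F=a(\zeta_j-\varphi_j).$$
Let $\langle\cdot\rangle_T$ denote the average over $[0,T]$ along the flow of $X'$. Then
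$$\langle\varphi\rangle_T=\varphi+X'g^T,\qquad g^T=\int_0^T(1-t/T)\,\varphi\circ\exp(tX')\,dt.$$
The set $\varphi_j=\zeta_j$ is invariant, and hence so are the sets where $\varphi_j-\zeta_j$ is positive or negative. Thus $\langle\varphi_j\rangle_T-\zeta_j$ has everywhere the same sign as $\varphi_j-\zeta_j$. On its zero set, its differential is an average of positive multiples of $d\varphi_j$, so it does not vanish.

Take $\chi\in C_0^\infty(\mathbf R;[0,1])$ with small support, equal to 1 near 0, and put
$$g=g^T+\sum_{\zeta_j\le\max\varphi+1}\chi(\langle\varphi\rangle_T-\zeta_j)\langle g_j\rangle_T .$$
Since $X'\langle\varphi\rangle_T$ and $X'\langle g_j\rangle_T$ are $O(1/T)$, both $\varphi+X'g$ and $\langle\varphi_j\rangle_T$ equal $\langle\varphi\rangle_T+O(1/T)$. They coincide where $\langle\varphi\rangle_T$ is close to $\zeta_j$. For large $T$ we may therefore replace every $g_j$ by $g$. In particular, the $\Lambda_\nu$ are pairwise disjoint.

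An invariant surface in $S^*Y$ is Lagrangian. Weinstein's theorem and the Birkhoff normal form with Borel summation (see [CdV, HSV]) give a smooth canonical transformation $\kappa_\nu$, from a neighborhood of $\mathbf T^2\times\{I_\nu\}$ in $T^*\mathbf T^2$ onto a neighborhood of $\Lambda_\nu$, such that
$$p\equiv p_\nu(I)$$
in the new coordinates $(\theta,I)$. Here and below, $\equiv$ means equality to infinite order at $I=I_\nu$.

We let $2\pi I_\nu$ be the actions of $\Lambda_\nu$, so that $\kappa_\nu^*(\xi\cdot dx)-I\cdot d\theta$ is exact. Averaging the identity $\langle\xi\cdot dx,H_p\rangle=2p$ over $\Lambda_\nu$ gives $I_\nu\cdot p_\nu'(I_\nu)=2$. The vector $p_\nu'(I_\nu)$ is Diophantine. By Fourier series and Borel's lemma, we can therefore solve
$$H_pu\equiv f-\langle f\rangle \tag{2.1}$$
for every smooth $f$, where $\langle f\rangle(I)$ is the mean value in $\theta$.

Put $q=(2Q)^{2/3}$. For a complex valued $G\in C_0^\infty(T^*Y)$, define
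$$\beta_j=\omega\zeta_jq+iH_pG,\qquad b_j=-\frac{\operatorname{Im}\beta_j}{2c_0}\Big|_{S^*Y}=\zeta_ja-X\Big(\frac{\operatorname{Re}G}{c_0}\Big). \tag{2.2}$$
Start with a real function $G^0$ equal to $c_0g$ on $S^*Y$, and let $\beta_j^0$ be the corresponding functions. Near $\Lambda_\nu$, with $j=j(\nu)$, solve $iH_pG^1\equiv\langle\beta^0_j\rangle-\beta_j^0$ and add $\chi(|I-I_\nu|/\rho)G^1$ to $G^0$. Since $H_pI\equiv0$, we get
$$\beta_j\equiv(1-\chi)\beta_j^0+\chi\langle\beta_j^0\rangle,\qquad \langle\beta_j^0\rangle\equiv\omega\zeta_j\langle q\rangle .$$
The remainder in the first relation is $O(|I-I_\nu|^2)$, uniformly in $\rho$.

We check that the level sets are unchanged. We have
$$-\operatorname{Im}\beta_j^0-2c_0F=n(\theta)\cdot(I-I_\nu)+O(|I-I_\nu|^2),$$
where $\det(n(\theta),p_\nu'(I_\nu))$ never vanishes and so has a fixed sign. Convex combinations of $n(\theta)$ and $\langle n\rangle$ have the same property. Hence, for small $\rho$, the set $b_j=F$ is unchanged and still regular. For $i\neq j$, the function $b_i$ changes by $O(\rho)$ and stays away from $F$ near $\Lambda_\nu$. We have obtained:

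**Proposition 2.1.** *There is a function $G\in C_0^\infty(T^*Y)$ with the following properties.*

*a) For every $j$, $F$ is a regular value of $b_j$, and $\{b_j=F\}=\bigcup_{j(\nu)=j}\Lambda_\nu$.*

*b) Near $\Lambda_\nu$ we have $p\equiv p_\nu(I)$ and $\beta_{j(\nu)}\equiv\omega\zeta_{j(\nu)}q_\nu(I)$, where $q_\nu=\langle q\rangle$. The differentials $dp_\nu$ and $dq_\nu$ are linearly independent at $I_\nu$.*

## 3. Complex scaling and exponential weights

From now on $h>0$ is small, and
$$\epsilon=h^{2/3},\qquad z=h^2\lambda^2,\qquad R=-h^2\Delta_Y.$$
We write $H_h^s$ for the semiclassical Sobolev spaces. We let $\operatorname{Op}$ be an $h$-quantization on $Y$ which takes real symbols to symmetric operators. We also use it for operator valued symbols, as in [DiSj, Chapter 13].

Let $(x,y)\in Y\times\mathbf R_+$ be normal coordinates outside $\mathcal O$. After conjugation by the square root of the Jacobian, $-\Delta$ becomes $D_y^2+\mathcal L(y)$. Here $\mathcal L(y)$ is a second order differential operator on $Y$, with coefficients analytic in $x$ and holomorphic in $y$ near 0. It is symmetric for real $y$, its principal symbol is $p-2yQ+O(y^2)$, and $\mathcal L(0)+\Delta_Y$ is multiplication by a function.

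We recall the result of complex scaling up to the boundary ([SZ95, Section 2], with the angle $\pi/3$ of [HaLe]; see also [SZ99, Ji]). It gives an operator $P$ on $L^2(Y\times\mathbf R_+)$, for a density equal to $dx\,dy$ near $y=0$, with domain $H^2\cap H^1_0$. For small $y_0>0$ and $z$ close to 1, it has the following properties.

(i) $P-z$ is Fredholm of index 0. The eigenvalues of $P$ near 1 are the numbers $h^2\lambda^2$, where $\lambda$ is a resonance with $\operatorname{Re}\lambda>0$, and the multiplicities agree.

(ii) For $y\le4y_0$ we have $P=\omega(hD_y)^2+h^2\mathcal L(e^{i\pi/3}y)$.

(iii) $P$ is elliptic, and for $y\ge y_0/2$ its principal symbol takes its values in a sector $c\le-\arg\le\pi-c$, with $c>0$. Consequently $\|u\|_{H_h^2}\le C(\|Pu\|+\|u\|)$. If $u$ is supported in $y\ge y_0/2$, then $\|u\|_{H_h^2}\le C\|(P-z)u\|$.

We want to conjugate $P$ by $\exp(\epsilon G(x,hD)/h)$. This is where the analyticity of $Y$ is used. Identify $Y$ with $S^2$ by the Gauss map. Let $x_i$ be the coordinate functions and $L_i$ the angular momentum operators, $i=1,2,3$.

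Say that an operator $B$ has *width* $\le l$ if its kernel is supported in $|x-x'|\le hl$, and each function $t\mapsto e^{itL_i}Be^{-itL_i}$ is a trigonometric polynomial of degree $\le l$. Widths add under composition. Multiplication by a spherical harmonic of degree $l$ has width $\le l$. If $B$ is bounded and of width $\le l$, we apply Bernstein's inequality to the matrix elements of $e^{itx_i}Be^{-itx_i}$ and $e^{itL_i}Be^{-itL_i}$, and get
$$\|[x_i,B]\|\le hl\|B\|,\qquad\|[hL_i,B]\|\le hl\|B\|. \tag{3.1}$$

Put $M=h^{-1/10}$. Write $G(x,\xi)=\int_{\mathbf R^3}\widehat G(x,w)e^{iw\cdot(x\times\xi)}dw$, with $\widehat G$ smooth in $x$ and Schwartz in $w$. Let
$$\mathbf G_0=\int\chi(|w|/M)\,\widehat G(x,w)\,e^{ihw\cdot L}\,dw .$$
In local coordinates, the rotation $e^{ihw\cdot L}$ has the symbol $\exp(iw\cdot(x\times\xi)+O(h|w|^2|\xi|))$. Hence $\mathbf G_0$ is a compactly microlocalized $h$-pseudodifferential operator with principal symbol $G$ and a full expansion in powers of $h$. Its kernel is supported in $|x-x'|\le hM$. Duhamel's formula and the Fourier representation of an extension of $\widehat G(\cdot,w)$ to $\mathbf R^3$ give
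$$\|[\mathbf G_0,B]\|\le C\max_i\big(\|[x_i,B]\|+\|[hL_i,B]\|\big).$$

The group $SO(3)$ acts on operators by conjugation. Let $\mathbf G$ be the projection of $\mathbf G_0$ onto the representations of spin $\le M$. Then $\mathbf G$ has width $\le M$. It is an integral of rotated copies of $\mathbf G_0$ against a function whose $L^2$ norm, and hence $L^1$ norm, is $O(M^{3/2})$. All iterated commutators of $\mathbf G_0$ with the $L_i$ are $O(1):H_h^{-N}\to H_h^N$, so $\mathbf G-\mathbf G_0=O(h^\infty)$ in these norms.

If $B$ has width $\le l$, then $[\mathbf G,B]$ has width $\le l+M$, and (3.1) gives
$$\|[\mathbf G,B]\|\le C_1hl\|B\|,\qquad C_1=O(M^{3/2}).$$
For complex $\sigma$ with $|\sigma|\le h^{1/3}$ we have $C_1M|\sigma|=O(h^{1/12})$. Iteration then gives
$$\sum_{k\ge0}\frac{|\sigma/h|^k}{k!}\|\operatorname{ad}_{\mathbf G}^kB\|\le\sum_{k\ge0}\frac{(C_1|\sigma|)^k}{k!}\,l(l+M)\cdots(l+(k-1)M)\,\|B\|\le e^{2C_1|\sigma|l}\|B\|. \tag{3.2}$$

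The spherical harmonic components of an analytic function are $O(e^{-l/C})$. By (3.2), conjugation by $e^{\sigma\mathbf G/h}$ therefore takes multiplication by such a function to an operator of norm $O(1)$. For $|\alpha|\le2$, the commutator $[\mathbf G,(hL)^\alpha]$ is $O(h)$ and has width $\le M+2$. By (3.2) again, the conjugation changes $(hL)^\alpha$ by $O(|\sigma|)$.

Now $h^2\mathcal L(e^{i\pi/3}y)$ is a finite sum of products of operators of these two kinds. Its conjugate is thus holomorphic in $\sigma$ and $O(1):H_h^2\to L^2$ for $|\sigma|\le h^{1/3}$. By the Cauchy inequalities, the Taylor expansion in $\sigma$ with $N$ terms has a remainder $O(h^{N/3})$ when $|\sigma|\le\epsilon$. The Taylor coefficients are the pseudodifferential operators $(h^{-1}\operatorname{ad}_{\mathbf G})^kh^2\mathcal L/k!$.

Take $\chi_0(y)$ equal to 1 on $[0,2y_0]$ and supported in $y<3y_0$. Put
$$P_G=e^{\epsilon\chi_0(y)\mathbf G/h}\,P\,e^{-\epsilon\chi_0(y)\mathbf G/h}.$$
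This conjugation preserves the domain and takes $hD_y$ to $hD_y+i\epsilon\chi_0'\mathbf G$. We conclude:

**Proposition 3.1.** *$P_G$ has the same eigenvalues as $P$, and $P_G-P=O(\epsilon):H^2_h\to L^2$. In particular, (i) and the estimates in (iii) hold for $P_G$. For $y\le2y_0$,*
$$P_G=\omega(hD_y)^2+h^2\mathcal L(e^{i\pi/3}y)+\epsilon P_1(y)+O(h^\infty). \tag{3.3}$$
*The remainder acts in $x$ only, from $H_h^2(Y)$ to $L^2(Y)$. The $P_1(y)$ form a smooth family of compactly microlocalized pseudodifferential operators with expansions in powers of $h^{1/3}$, and $P_1(0)=\operatorname{Op}(iH_pG)+O(\epsilon)$.*

Put $t=y/\epsilon$ and identify $L^2(dy)$ unitarily with $L^2(dt)$. Modify $Q$ outside $\{1/4\le p\le4\}$ so that it is positive, and constant outside a compact set. The leading part of (3.3) is then $R+\epsilon\operatorname{Op}(\omega A+iH_pG)$, where
$$A(x,\xi)=D_t^2+2Q(x,\xi)t,\qquad\text{with domain }\ \mathcal D=\{v\in H^2\cap H_0^1(\mathbf R_+);\ tv\in L^2\}.$$
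The selfadjoint operator $A$ has the simple eigenvalues $\zeta_jq$. Its real normalized eigenfunctions $e_j(x,\xi,t)$ are multiples of $\mathrm{Ai}((2Q)^{1/3}t-\zeta_j)$.

Let $\psi\in C_0^\infty(]1/4,4[)$ be real and equal to 1 on $[1/2,2]$. Let $\chi_1(y)\in[0,1]$ be supported in $y<y_0$ and equal to 1 near $[0,y_0/2]$. Fix $J\ge\max j(\nu)$ and put
$$\mathbf e_j=\chi_1\operatorname{Op}(\psi(p)e_j),\qquad\mathbf e=(\mathbf e_1,\dots,\mathbf e_J):L^2(Y)^J\to L^2(Y\times\mathbf R_+),$$
$$\mathbf B=\operatorname{diag}(\operatorname{Op}\beta_j)_{j\le J}.$$
The $e_j$ are Schwartz functions of $t$ and vanish at $t=0$. So (3.3) and the symbolic calculus give
$$P_G\mathbf e=\mathbf e(R+\epsilon\mathbf B)+O(h),\qquad\mathbf e^*P_G=(R+\epsilon\mathbf B)\mathbf e^*+O(h),\qquad \mathbf e^*\mathbf e=\psi(R)^2+O(h). \tag{3.4}$$
The second relation holds as operators from $H^2_h\cap H_0^1$ to $L^2$.

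## 4. Formal resonance asymptotics

Fix $\nu$ and write $j=j(\nu)$, $e=e_j$. By [HiSj04, Theorem 2.4], $\kappa_\nu$ is quantized by a microlocally unitary Fourier integral operator $U_\nu$ for which Egorov's theorem holds with an error $O(h^2)$ on the level of Weyl symbols. (Analyticity of $\kappa_\nu$ is not needed there when errors $O(h^\infty)$ are allowed.) The operator $U_\nu$ maps $L^2(Y)$ to a space of Floquet periodic functions on $\mathbf T^2$, with the orthonormal basis
$$e^{ik\cdot\theta},\qquad k\in\mathbf Z^2+\mu_\nu/4.$$
Only the Maslov index $\mu_\nu\in\mathbf Z^2$ appears here, since $\kappa_\nu$ conserves actions.

Conjugate (3.3) by $U_\nu$ and Taylor expand in $y=\epsilon t$. We get
$$\epsilon\omega D_t^2+\sum_{l\ge0}h^{l/3}T_l(\theta,hD_\theta,t),$$
where the left symbols $T_l$ are polynomials in $t$, and
$$T_0\equiv p_\nu(I),\qquad T_1=0,\qquad T_2=2\omega tQ+iH_pG,\qquad T_3\equiv0 .$$
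The last relation holds because $R$ has subprincipal symbol zero.

We look for an eigenfunction $\Psi(\theta,I,t;h)e^{ik\cdot\theta}$, with $I=hk$, and an eigenvalue $z_\nu(I;h)$, where
$$\Psi\sim\sum_{l\geq0} h^{l/3}\Psi_l,\quad\Psi_0=e,\qquad z_\nu\sim p_\nu(I)+\epsilon\omega\zeta_jq_\nu(I)+\sum_{l\ge3}h^{l/3}z_l(I).$$
The $\Psi_l$ should be Schwartz functions of $t$ which vanish at $t=0$. By Proposition 2.1 b),
$$\omega D_t^2+T_2-\omega\zeta_jq_\nu\equiv\omega(A-\zeta_jq).$$
So the equations of order $h^{l/3}$ hold to infinite order at $I_\nu$ for $l\le2$. For $l\ge3$ they read
$$\omega(A-\zeta_jq)\Psi_{l-2}+p_\nu'(I)\cdot D_\theta\Psi_{l-3}-z_le\equiv V_l . \tag{4.1}$$
Here $V_3=0$. Once $z_3=0$ is known, $V_l$ depends only on the $\Psi_n$ with $n\le l-4$ and the $z_n$ with $n<l$.

Write $\Psi_n=\alpha_ne+\Psi_n^\perp$, where $\Psi^\perp_n$ is orthogonal to $e$ in $L^2(\mathbf R_+)$. Since $e$ is real and normalized, $(D_\theta e|e)=0$. For $l=3$, the component of (4.1) along $e$ therefore gives $z_3=0$. The orthogonal component determines $\Psi_1^\perp$, because $A-\zeta_jq$ is invertible on $e^\perp$.

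For $l\ge4$, the function $\Psi^\perp_{l-3}$ is known from the preceding step. The component along $e$ is
$$p_\nu'(I)\cdot D_\theta\alpha_{l-3}-z_l\equiv\text{a known function}.$$
This determines $z_l$ and $\alpha_{l-3}$ as in (2.1). The orthogonal component then determines $\Psi_{l-2}^\perp$.

We take asymptotic sums which are continuous in $h$. A function which vanishes to infinite order at $I_\nu$ is $O(h^\infty)$ for $|I-I_\nu|\le h^\delta$. We thus get the formal result:

**Proposition 4.1.** *Let $\delta>0$. For $k\in\mathbf Z^2+\mu_\nu/4$ with $|hk-I_\nu|\le h^\delta$, put*
$$u_{\nu,k}=\chi_1U_\nu^*\big(\Psi(\theta,hk,t;h)e^{ik\cdot\theta}\big),\qquad z_{\nu,k}=z_\nu(hk;h).$$
*Then $(P_G-z_{\nu,k})u_{\nu,k}=O(h^\infty)$, and*
$$z_\nu(I;h)=p_\nu(I)+\epsilon\omega\zeta_{j(\nu)}q_\nu(I)+O(h^{4/3}).$$

## 5. Justification via a Grushin problem

We begin with an a priori estimate. For use in the next section, we prove it for
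$$P_\tau=P_G-i\tau\epsilon\,\mathbf e\mathbf e^*,$$
where $\tau\ge0$ is fixed. Assume that
$$z=1+o(1),\quad\operatorname{Im}z=O(\epsilon),\quad\|u\|=1,\quad\|(P_\tau-z)u\|=\epsilon\eta,\quad\eta\le1. \tag{5.1}$$
By (iii), $\|u\|_{H^2_h}=O(1)$ and $(1-\chi_1)u=O(\epsilon)$.

Write $1=\psi_-+\psi_0+\psi_+$, with smooth functions $\psi_\bullet\geq0$ supported in $]-\infty,3/4[$, $]1/2,2[$ and $]3/2,\infty[$ respectively. Put $u_\bullet=\psi_\bullet(R)\chi_1u$. The cutoffs commute with $P_\tau$ up to $O(h)$, so
$$\|(P_\tau-z)u_\bullet\|\le\epsilon\eta+O(h).$$
If $y_0$ is small enough, (3.3) gives
$$-\operatorname{Re}((P_\tau-z)u_-|u_-)\ge c\|u_-\|^2-O(h^\infty),$$
$$\operatorname{Re}\big(e^{i\pi/3}((P_\tau-z)u_+|u_+)\big)\ge c\|u_+\|^2-O(h^\infty).$$
Hence $u_\pm=O(\epsilon)$. Since $Q>0$ on the support of $\psi_0(p)$, Gårding's inequality also gives
$$-\operatorname{Im}((P_\tau-z)u_0|u_0)\ge c\big(\|hD_yu_0\|^2+\|y^{1/2}u_0\|^2\big)-O(\epsilon).$$
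In the variable $t$, it follows that $\|D_tu_0\|+\|t^{1/2}u_0\|=O(1)$. Put $v=\chi(h^{1/6}t)u_0$. Then
$$\|u-v\|=O(h^{1/12}),\qquad\|(P_\tau-z)v\|=\epsilon\,O(\eta+h^{1/6}).$$

On the support of $v$ we have $y^2=O(h)$. Therefore
$$(P_\tau-z)v=(\mathcal X-i\epsilon\mathcal S)v+O(h),$$
with the symmetric operators
$$\mathcal X=R-\operatorname{Re}z-\epsilon\operatorname{Op}\big(\tfrac12A+H_p\operatorname{Im}G\big),$$
$$\mathcal S=\operatorname{Op}\big(\tfrac{\sqrt3}2A-H_p\operatorname{Re}G\big)+\epsilon^{-1}\operatorname{Im}z+\tau\mathbf e\mathbf e^* .$$
The symbols of all the terms commute with one another, and $D_t^2$ commutes exactly with operators acting in $x$ only. Using the Dirichlet condition to integrate by parts, we get
$$\operatorname{Im}(\mathcal Xv|\mathcal Sv)=O(h)\|(1+t)^{1/2}v\|^2=O(h).$$
Hence
$$\|(\mathcal X-i\epsilon\mathcal S)v\|^2=\|\mathcal Xv\|^2+\epsilon^2\|\mathcal Sv\|^2+O(\epsilon^2h^{1/3}),$$
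and so $\|\mathcal Sv\|=O(\eta+h^{1/6})$ and $\|\mathcal Xv\|=O(\epsilon)$. The first bound gives $\operatorname{Op}(A)v=O(1)$, so $v$ is $O(h^{-1/6})$ in $L^2(Y;\mathcal D)$. The second then gives $(R-\operatorname{Re}z)v=O(\epsilon)$.

The principal symbol $S$ of $\mathcal S$ has the eigenvectors $e_j$. On $S^*Y$ its eigenvalues are
$$-\operatorname{Im}\beta_j+\epsilon^{-1}\operatorname{Im}z+\tau1_{j\le J}. \tag{5.2}$$
By a partition of unity and the composition formula, we obtain:

**Lemma 5.1.** *Assume (5.1). Let $\gamma$ be a smooth compactly supported symbol with values in the bounded operators from $L^2(\mathbf R_+)$ to a Hilbert space. Assume that locally $\gamma=\gamma_1S+\gamma_2(p-1)$, with smooth $\gamma_1,\gamma_2$ of the same kind. Then*
$$\|\operatorname{Op}(\gamma)v\|=O(\eta+h^{1/6}+|\operatorname{Re}z-1|).$$

The condition on $\gamma$ is automatic near points where $p\ne1$ or where $S$ is invertible.

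Now let $\tau=0$ and $0<\delta\le1/12$, and let $z$ belong to the rectangle
$$\mathcal R:\qquad|\operatorname{Re}z-1|\le h^{2\delta},\qquad|\epsilon^{-1}\operatorname{Im}z+2c_0F|\le h^{2\delta}. \tag{5.3}$$
Let $\mathcal I$ be the set of all pairs $(\nu,k)$ in Proposition 4.1. Define
$$R_+u(\nu,k)=(U_\nu\mathbf e_{j(\nu)}^*u\,|\,e^{ik\cdot\theta}),\qquad R_-c=\sum_{\mathcal I}c(\nu,k)u_{\nu,k},\qquad c\in\ell^2(\mathcal I).$$
Since $\Psi=e+O(h^{1/3})$ as a symbol, $R_-=R_+^*+O(h^{1/3})$. Both operators are $O(1)$. As the tori are disjoint, $R_+R_-=1+O(h^{1/3})$. Proposition 4.1, together with (3.4) and Proposition 2.1 b), gives
$$P_GR_-=R_-D+O(h^\infty),\qquad R_+P_G=D_0R_++O(h). \tag{5.4}$$
Here $D=\operatorname{diag}(z_{\nu,k})$, and $D_0$ is the diagonal matrix formed with the first two terms of $z_\nu$.

We claim that
$$R_+u=0\quad\Longrightarrow\quad\|(P_G-z)u\|\ge\epsilon h^{2\delta}\|u\|. \tag{5.5}$$
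Suppose that (5.1) holds with $\eta\le h^{2\delta}$. In $S$ we may replace $\epsilon^{-1}\operatorname{Im}z$ by $-2c_0F$, at the cost of an error $O(h^{2\delta})$. The eigenvalues (5.2) then become $2c_0(b_j-F)$. So $S$ is invertible on $S^*Y$ outside the tori. Near $\Lambda_\nu$, it is invertible on $e_{j(\nu)}^\perp$.

Let $\chi_\nu$ be a real cutoff supported close to $\Lambda_\nu$ and equal to 1 near it. Lemma 5.1 applies to
$$\gamma=\psi(p)\Big(1-\sum_\nu\chi_\nu^2e_{j(\nu)}e_{j(\nu)}^*\Big).$$
It also applies to $\gamma=\chi_\nu(I-I_\nu)e_{j(\nu)}^*$. Indeed, $p-1$ and the eigenvalue of $S$ with index $j(\nu)$ vanish on $\Lambda_\nu$ with independent differentials, so the components of $I-I_\nu$ are smooth combinations of them.

For $w_\nu=U_\nu\operatorname{Op}(\chi_\nu)\mathbf e_{j(\nu)}^*v$, these two choices give
$$\sum_\nu\|w_\nu\|^2=1+o(1),\qquad\|(hD_\theta-I_\nu)w_\nu\|=O(h^{2\delta}).$$
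The part of $w_\nu$ with $|hk-I_\nu|>h^\delta$ is thus $O(h^\delta)$. Hence $\|R_+u\|=1+o(1)$, which proves (5.5).

Consider the Grushin problem
$$(P_G-z)u+R_-u_-=f,\qquad R_+u=f_+ . \tag{5.6}$$
Suppose first that $f_+=0$. Apply $R_+$ to the first equation and use (5.4) and (iii). This gives
$$\|u_-\|+\|(P_G-z)u\|\le C\|f\|+Ch\|u\|.$$
Since $h\ll\epsilon h^{2\delta}$, (5.5) gives $\|u\|\le C(\epsilon h^{2\delta})^{-1}\|f\|$, and then $\|u_-\|\le C\|f\|$. The problem has index 0, so it is well posed.

If $f=0$, put $c=(R_+R_-)^{-1}f_+$. By (5.4), the pair $u=R_-c$, $u_-=(z-D)c$ solves (5.6) up to $O(h^\infty)$. In the usual notation for the inverse of (5.6) (see [SZ07]), we get
$$E=O(h^{-1}),\qquad E_\pm=O(1),\qquad E_{-+}(z)=(z-D)(R_+R_-)^{-1}+O(h^\infty).$$
The eigenvalues of $P_G$ in $\mathcal R$ are the zeros of $\det E_{-+}$, with multiplicities, and $(P_G-z)^{-1}=E-E_+E_{-+}^{-1}E_-$. Rouché's theorem for matrices now gives:

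**Proposition 5.2.** *Let $N\ge3$ and let $h$ be small. If $z\in\mathcal R$ lies outside the discs $|z-z_{\nu,k}|<h^N$, then $(P_G-z)^{-1}=O(h^{-N})$. Each component of the union of these discs whose closure lies in $\mathcal R$ contains as many eigenvalues as centers.*

It remains to eliminate $h$. Since $I_\nu\cdot p_\nu'(I_\nu)=2$, the equation $p_\nu(h_II)=1$ defines a function $h_I$, homogeneous of degree $-1$, on a small open cone $\Gamma_\nu\ni I_\nu$. Put
$$K_\nu(I)=\frac1{h_I},\qquad a_\nu(I)=2^{-2/3}q_\nu(h_II),\qquad\lambda_\nu(I)=\frac{z_\nu(h_II;h_I)^{1/2}}{h_I}. \tag{5.7}$$
Then $\lambda_\nu$ has the expansion (1.5). Moreover $\zeta_{j(\nu)}a_\nu(I_\nu)=F$, and $dK_\nu$, $da_\nu$ are linearly independent on $\Gamma_\nu$.

Let $\lambda$ belong to (1.4), where we may assume that $\delta$ is small. Take $h=1/\operatorname{Re}\lambda$, and use Proposition 5.2 with the exponent $\delta/3$ in place of $\delta$. The point $h^2\lambda^2$ lies well inside $\mathcal R$. If $\lambda_\nu(k)$ or $h^{-1}z_{\nu,k}^{1/2}$ is within distance 1 of $\lambda$, then $hk=I_\nu+O(h^\delta)$, by the independence of $dp_\nu$ and $dq_\nu$.

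For such a $k$, and for $h'$ between $h$ and $h_k$, the point $z_\nu(h'k;h')$ lies well inside the rectangle (5.3) with parameter $h'$. Hence the continuous function
$$h'\mapsto z_\nu(h'k;h')^{1/2}/h'$$
stays within $O(h^\infty)$ of the set of resonances. There are only $O(h^{-3})$ resonances of modulus $O(1/h)$ [Me], so this function varies by $O(h^\infty)$. Thus $h^{-1}z_{\nu,k}^{1/2}=\lambda_\nu(k)+O(h^\infty)$, and we have proved our first main result.

**Theorem 5.3.** *Let $\mathcal O\subset\mathbf R^3$ be a strictly convex analytic obstacle as in the introduction. Let $F$ be admissible, and let $\delta>0$, $N\ge1$. Consider the discs*
$$|\lambda-\lambda_\nu(k)|<|k|^{-N},\qquad k\in\Gamma_\nu\cap(\mathbf Z^2+\mu_\nu/4),$$
*where $\lambda_\nu$ is defined by (5.7) and has the expansion (1.5).*

*If $r_0$ is large enough, every resonance in the region (1.4) belongs to one of these discs. Each component of their union which meets (1.4) contains as many resonances as centers, counted with multiplicity. The statement is uniform for $F$ in a uniform set.*

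For fixed $\nu$, the centers are at mutual distance at least $|k|^{-2/3}/C$. So each such component consists of a bounded number of discs.

## 6. Weyl asymptotics

Write $z=1+\epsilon w$, with $w=w_1+iw_2$ in a compact subset of the strip $|w_2|<C_0$. We choose
$$C_0>\max\big(2c_0F,\ 1+\sup_{j,x,\xi}\operatorname{Im}\beta_j\big).$$
Then we choose $J$ and $\tau$ so large that
$$-\operatorname{Im}\beta_j-C_0+\tau1_{j\le J}\ge1\quad\text{for all }j.$$
By (5.2), $S$ is invertible on $S^*Y$. Lemma 5.1 with $\gamma=\psi(p)$ shows that $\eta$ in (5.1) is bounded from below. Since the index is 0,
$$(P_\tau-z)^{-1}=O(1/\epsilon). \tag{6.1}$$

Put
$$\mathcal K(w)=i\tau\epsilon\,\mathbf e^*(P_\tau-z)^{-1}\mathbf e .$$
This is a holomorphic family of trace class operators. We have
$$P_G-z=\big(1+i\tau\epsilon\,\mathbf e\mathbf e^*(P_\tau-z)^{-1}\big)(P_\tau-z).$$
So the eigenvalues of $P_G$ are the zeros of $\det_2(1+\mathcal K)=\det(1+\mathcal K)e^{-\operatorname{tr}\mathcal K}$, with multiplicities. Moreover,
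$$(1+\mathcal K)^{-1}=1-i\tau\epsilon\,\mathbf e^*(P_G-z)^{-1}\mathbf e. \tag{6.2}$$
We shall study the subharmonic functions
$$u_h(w)=\mathcal N^{-1}\log|{\det}_2(1+\mathcal K(w))|,\qquad\mathcal N=\epsilon h^{-2}.$$

We use two standard consequences of the Weyl law with sharp remainder ([DiSj, Chapter 10], [Hö, Chapter 29]). Let $H=(R-1)/\epsilon$, and let $c$ be a symbol which is constant outside a compact set. First, if $f$ is rational, without real poles and $O(s^{-2})$ at infinity, then
$$\mathcal N^{-1}\operatorname{tr}\big(f(H)\operatorname{Op}(c)\big)\to\frac{|Y|}{4\pi}\int f(s)\,ds\int_{S^*Y}c\,dm. \tag{6.3}$$
Second, if $c$ is real, then $H+\operatorname{Op}(c)$ has $O(\vartheta\mathcal N)$ eigenvalues in any subinterval of length $\vartheta\ge h^{1/3}$ of a fixed bounded interval.

Let $\varrho=(H+\mathbf B-i\tau-w)^{-1}$. Then
$$\varrho=O(1),\qquad(R-1)\varrho=O(\epsilon),\qquad\|\varrho\|_{HS}=O(\mathcal N^{1/2}).$$
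Call an operator *negligible* if its norm is $O(h^{1/3})$ and its Hilbert–Schmidt norm is $O(h^{1/3}\mathcal N^{1/2})$. Since $|1-\psi(E)^2|\le C|E-1|/(1+E)$ for $E\ge0$, and $\|(1+R)^{-1}\|_{HS}=O(1/h)$, the operator $(1-\mathbf e^*\mathbf e)\varrho$ is negligible. By (3.4),
$$\epsilon^{-1}(P_\tau-z)\mathbf e\varrho=\mathbf e+\text{negligible}.$$
Together with (6.1), this gives
$$\mathcal K=i\tau\varrho+\text{negligible}. \tag{6.4}$$

We next compute traces. For a large constant $M_0$, we have $\|\mathbf B-i\tau-w+iM_0\|<M_0$, uniformly in $h$, because $\operatorname{Im}(\mathbf B-i\tau-w)\le-1/2$. So $\varrho$ has a geometrically convergent Neumann expansion around $(H-iM_0)^{-1}$. The commutator of the latter operator with $\operatorname{Op}(c)$ is negligible, since $[H,\operatorname{Op}(c)]=O(h^{1/3})$.

It follows from (6.3) and (6.4) that, for any product of at least two factors $\mathcal K$ or $\mathcal K^*$, the trace divided by $\mathcal N$ converges. The limit is the integral of the corresponding product of
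$$\mathsf k=\frac{i\tau}{s+\beta_j-i\tau-w}$$
and $\bar{\mathsf k}$, with respect to the measure $\frac{|Y|}{4\pi}\sum_{j\le J}ds\,dm$. The convergence is locally uniform in $w$.

With $T=(1+\mathcal K)^*(1+\mathcal K)-1$, we have
$$2\mathcal Nu_h=\operatorname{tr}\big(\log(1+T)-T+\mathcal K^*\mathcal K\big).$$
The operators $T$ are uniformly bounded, and their normalized moments of order $\ge2$ converge. The function $(\log(1+x)-x)/x^2$ is continuous for $x>-1$ and tends to $-\infty$ as $x\to-1$. Hence, if $w_h\to w$,
$$\limsup u_h(w_h)\le\frac{|Y|}{4\pi}\sum_j\iint\big(\log|1+\mathsf k|-\operatorname{Re}\mathsf k\big)\,ds\,dm=\Phi(w_2). \tag{6.5}$$
The integral in $s$ is elementary, and we find
$$\Phi(w_2)=\frac{|Y|}2\sum_j\int(\operatorname{Im}\beta_j-w_2)_+\,dm.$$

We claim that
$$u_h(w_h)\to\Phi(w_2)\quad\text{if}\quad\|(1+\mathcal K(w_h))^{-1}\|\le h^{-C}. \tag{6.6}$$
Only the small singular values of $1+\mathcal K$ have to be controlled. Let $h^{1/6}\le\vartheta\le\vartheta_0\ll1$, and suppose that $\|(1+\mathcal K)f\|\le\vartheta\|f\|$. By (6.4), $\tilde f=\varrho f$ satisfies
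$$\|(H+\mathbf B-w)\tilde f\|\le C\vartheta\|\tilde f\|.$$
Since $[H+\operatorname{Re}\mathbf B,\operatorname{Im}\mathbf B]=O(h^{1/3})$, it follows that
$$\|(H+\operatorname{Re}\mathbf B-w_1)\tilde f\|\le C\vartheta\|\tilde f\|.$$
By the min-max principle, $1+\mathcal K$ has $O(\vartheta\mathcal N)$ singular values $\le\vartheta$. Under the assumption in (6.6), the singular values below $\vartheta_0$ therefore contribute
$$O\big(\vartheta_0\log(1/\vartheta_0)+h^{1/6}\log(1/h)\big)$$
to $u_h$. This proves (6.6).

For $w_2>C_0-1$, (6.4) shows that $1+\mathcal K$ has a bounded inverse, so $u_h\to\Phi=0$ there. Put $w_F=-2c_0F$. By Proposition 5.2 and (6.2), every point of the line $w_2=w_F$ is the limit of points $w_h$ to which (6.6) applies.

We now use the compactness theorem for subharmonic functions and Hartogs' lemma [Hö, Theorem 4.1.9]. Every sequence $h\to0$ has a subsequence along which $u_h$ converges in $L^1_{\rm loc}$ to a subharmonic function $u$ on the strip, with
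$$u\le\Phi(w_2),\qquad u=0\ \text{ for }w_2>C_0-1,\qquad u=\Phi(w_F)\ \text{ for }w_2=w_F. \tag{6.7}$$
By the same theorem, the horizontal translates of all such functions $u$ form a bounded set in $L^1_{\rm loc}$.

Let $0\le\phi\in C_0^\infty(\mathbf R)$ have integral 1, and put $\phi_L=L^{-1}\phi(\cdot/L)$. Define
$$\bar u(w_2)=\int\phi_L(w_1)u(w_1+iw_2)\,dw_1.$$
Let $n_L$ be the image of the positive measure $\phi_L\Delta u/(2\pi)$ under $w\mapsto w_2$. Then
$$\bar u''=2\pi n_L+O(L^{-2}),$$
with the error in $L^1_{\rm loc}$. So $\bar u$ is continuous, and its derivative can only jump upwards.

By (6.7), $\bar u$ touches $\Phi$ from below at $w_F$. The function $\Phi$ is differentiable at this point, because the sets $b_j=F$ have measure zero. Hence $\bar u$ is differentiable at $w_F$, with $\bar u'(w_F)=\Phi'(w_F)$. Since $\bar u=0$ for $w_2>C_0-1$, we get $n_L(\{w_F\})=0$ and
$$n_L(]w_F,C_0[)=-\frac{\Phi'(w_F)}{2\pi}+O(L^{-2})=\frac{|Y|}{4\pi}\sum_jm\{b_j<F\}+O(L^{-2}).$$
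The sets $\{b_j<F\}$ and $\{b_j>F\}$ are invariant, and the Birkhoff average of $b_j$ is $\zeta_ja_\infty$. So $m\{b_j<F\}=m\{\zeta_ja_\infty\le F\}$.

Finally, $\Delta u_h/(2\pi)$ is $\mathcal N^{-1}$ times the counting measure of the eigenvalues, and it converges weakly to $\Delta u/(2\pi)$. Put $E=h^{-2}$, so that $\mathcal N=E^{2/3}$. An eigenvalue corresponds to a resonance $\lambda$ with
$$w_1=\frac{\operatorname{Re}\lambda^2-E}{E^{2/3}},\qquad w_2=-2c_0\ell(\lambda)+o(1).$$
Since the sequence $h\to0$ was arbitrary, we have shown that, as $E\to\infty$,
$$\sum_{\ell(\lambda)\le F}E^{-2/3}\phi_L\Big(\frac{\operatorname{Re}\lambda^2-E}{E^{2/3}}\Big)=\frac{|Y|}{4\pi}\sum_jm\{\zeta_ja_\infty\le F\}+O(L^{-2})+o(1).$$
The integral of each term with respect to $E$ tends to 1 as $\lambda\to\infty$. We integrate over $E\le r^2$, let $r\to\infty$, and then let $L\to\infty$. This gives our second main result.

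**Theorem 6.1.** *Let $\mathcal O\subset\mathbf R^3$ be a strictly convex analytic obstacle as in the introduction. Then the Weyl law (1.6) holds for every admissible level $F$.*

## 7. Application to deformations of the ball and to obstacles of revolution

Let $f$ be a real-analytic function on $S^2$, and assume that
$$f(x)+f(-x)\text{ is not constant.} \tag{7.1}$$
For small real $s$, let $\mathcal O_s$ be the obstacle bounded by $Y_s=\{(1+sf(x))x;\ x\in S^2\}$. If $X_0$ is the geodesic vector field of the round sphere, then
$$|\xi|_s=|\xi|(1-sf+O(s^2)),\qquad a=1-\tfrac23s(f+X_0^2f)+O(s^2).$$
Let $\Sigma\simeq S^2$ be the symplectic manifold of oriented great circles, and let $\hat f$ on $\Sigma$ be the mean of $f$ over these circles. This Funk transform is analytic and even, and it is non-constant by (7.1).

We apply $N$ steps of averaging along the periodic flow of $|\xi|$. This gives a homogeneous analytic canonical transformation, $O(s)$-close to the identity, after which
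$$|\xi|_s=|\xi|(1+sH_s)+O(s^N),$$
where $H_s=-\hat f+O(s)$ is an analytic function on $\Sigma$. Averaging also gives a function $g$ with
$$a-Xg=1-\tfrac23s\hat f+O(s^2). \tag{7.2}$$

The function $\hat f$ has finitely many critical values. Between them, $\Sigma$ is divided into annuli of closed orbits of the Hamilton flow of $\hat f$. The period cannot be constant on any of these annuli. Otherwise, by analyticity, the whole flow would be a circle action on $S^2$. Then $\hat f$ would have only one maximum point, which is impossible for an even function.

Given $\eta>0$, we can therefore choose a finite union $\mathcal C$ of compact intervals of regular values with two properties. The set $\hat f^{-1}(\mathcal C)$ has relative area $>1-\eta/4$, and on each of its components the period has non-vanishing derivative.

Over a slight enlargement of each such annulus, take homogeneous action-angle variables with $I_1=|\xi|$, and put $u=I_2/I_1$. Then
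$$|\xi|_s=I_1(1+s\varphi_s(u))+O(s^N),\qquad\varphi_0'\ne0,\quad\varphi_0''\ne0,$$
$$X=(1+O(s))\partial_{\theta_1}+s\varphi_s'(u)\partial_{\theta_2}+O(s^N).$$
A term $s^nb(\theta,u)$ in (7.2), with $n\ge2$, can be replaced by its mean in $\theta$, modulo $O(s^{n+1})$. For this we add to $g$ a term $s^ng_1(\theta,u)+s^{n-1}g_2(\theta_2,u)$. Cutting off in $u$ preserves (7.2). After finitely many steps we have, over the annuli,
$$a-Xg=1+s\alpha_s(u)+O(s^N),\qquad\alpha_0=-\tfrac23\hat f,\quad\alpha_0'\ne0. \tag{7.3}$$

We now use the KAM theorem in the form of [Pö, Theorem A]. For a Diophantine constant $\gamma$, it requires the perturbation to be $\ll\gamma\rho$ on a complex neighborhood of radius $\rho$ in the actions. Its error bounds, including the Lipschitz ones, are $O(\gamma^{-2}\rho^{-1})$ times the size of the perturbation. We apply it to $|\xi|_s^2/2$, whose integrable part has a Hessian determinant of order $|s|$, with
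$$N=20,\qquad\gamma=s^2,\qquad\rho=s^{10}.$$
By homogeneity we bring the resulting tori back to $S^*Y_s$.

The result is as follows. Let $\mathcal U$ be the set of $u_0$ for which the frequency vector $\Omega(u_0)$ of the integrable part satisfies $|k\cdot\Omega|\ge s^2|k|^{-2}$ for all $k\ne0$. For each $u_0\in\mathcal U$ there is a Diophantine torus. Its embedding differs from $\theta\mapsto(\theta,u_0)$ by $O(|s|^5)$, in every $C^n$ norm in $\theta$ and in the Lipschitz norm in $u_0$. The derivative of $\Omega_2/\Omega_1$ is of order $|s|$, so the complement of $\mathcal U$ has measure $O(|s|)$.

The mean value of $a$ on this torus is
$$c(u_0)=1+s\alpha_s(u_0)+O(|s|^5),$$
where the error is measured in the Lipschitz norm. We solve $Xg'=a-Xg-c(u_0)$ on the torus, with $g'=O(|s|^3)$, and extend $g'$ with the same bound and with support over the annulus. Then $a-X(g+g')$ still satisfies (7.2), and it equals $c(u_0)$ on the torus. Its derivative in $u$ is $s\alpha_0'+O(s^2)\ne0$. So over this annulus, its level set at $c(u_0)$ is regular and is exactly the torus.

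Consider the values $c\in1-\frac23s\,\mathcal C$ which are of the form $c(u_0)$ for every annulus over the interval in question. Adding the corrections $g'$ of these annuli, we see that $c$ is a barrier value. For fixed $s$, the bounds are uniform in $c$. By the Lipschitz estimates, these values fill $1-\frac23s\,\mathcal C$ up to a proportion $O(|s|)$. The union $\mathcal T$ of the corresponding tori satisfies
$$m(\mathcal T)>1-\eta/2 \tag{7.4}$$
for small $s$.

Fix $J$, let $j\le J$, and let $\mathcal F_j$ be the set of the numbers $\zeta_jc$. If $s$ is small and $i\ne j$, then $\zeta_jc/\zeta_i$ lies outside the range of $a$. Thus $\mathcal F_j$ is a uniform set of admissible levels. By the *$j$-th band* we mean the resonances with level in a small fixed interval around $\zeta_j$. By Theorem 6.1, or by [SZ99], it contains $(1+o(1))|Y_s|r^2/(4\pi)$ resonances with $1\le\operatorname{Re}\lambda\le r$.

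We next count the resonances given by Theorem 5.3 with $r\le\operatorname{Re}\lambda\le2r$. Let $0<\delta<1/2$, and divide the level axis into intervals $\mathcal J$ of length $(2r)^{-\delta}$. For each $\mathcal J$ that meets $\mathcal F_j$, pick $F\in\mathcal J\cap\mathcal F_j$ and use the corresponding $b_j$, $K_\nu$ and $a_\nu$.

Let $\Lambda'$ be a torus belonging to another level $F'\in\mathcal J\cap\mathcal F_j$. It is disjoint from $\{b_j=F\}$. So on $\Lambda'$, the function $b_j-F$ has a fixed sign and the mean value $F'-F$. Being Lipschitz, it is $O(r^{-\delta/3})$ there. Thus $\Lambda'$ lies within $O(r^{-\delta/3})$ of one of the $\Lambda_\nu$, where $Xb_j$ vanishes to infinite order. The Diophantine condition on $\Lambda'$ then gives $b_j=F'+O(r^{-\infty})$ on $\Lambda'$. Consequently, the part of $\mathcal T$ with levels in $\mathcal J$ has measure at most $(1+o(1))\,m\{b_j\in\mathcal J\}$.

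On the other hand, consider the sets
$$\{I\in\Gamma_\nu;\ r\le K_\nu(I)\le2r,\ \zeta_ja_\nu(I)\in\mathcal J\}.$$
They have perimeter $O(r)$ and area of order $r^{2-\delta}$. Since $\kappa_\nu$ preserves volume and $dK_\nu=dp_\nu/2$ at $I_\nu$, the sum of their areas is
$$(1+o(1))\,3r^2\,\frac{|Y_s|}{4\pi}\,m\{b_j\in\mathcal J\}.$$
This is also the number of lattice points $k$ which they contain. By (1.5),
$$\operatorname{Re}\lambda_\nu(k)=K_\nu(k)+O(r^{1/3}),\qquad\ell(\lambda_\nu(k))=\zeta_ja_\nu(k)+O(r^{-2/3}).$$
So all but a proportion $o(1)$ of these points give resonances with $r\le\operatorname{Re}\lambda\le2r$ and level in $\mathcal J$. We sum over $\mathcal J$ and over dyadic values of $r$, and use (7.4), to get:

**Theorem 7.1.** *Assume (7.1), and let $\eta>0$ and $J\ge1$. There is $s_0>0$ such that the following holds for $0<|s|<s_0$ and $j\le J$.*

*The obstacle $\mathcal O_s$ has a uniform set $\mathcal F_j$ of admissible levels with this property. For every $\delta\in\,]0,1/2[$ and all large $r$, a proportion at least $1-\eta$ of the resonances of the $j$-th band with $1\le\operatorname{Re}\lambda\le r$ lie in regions (1.4) with $F\in\mathcal F_j$. These resonances are given by (1.5), uniformly modulo $O(|\lambda|^{-\infty})$.*

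The conditions on $\mathcal C$ are stable under small changes of $f$, in the supremum norm on a fixed complex neighborhood of $S^2$. So $s_0$ is locally uniform in $f$, and the conclusion holds on an open set of analytic obstacles. Moreover, by (7.2) and Theorem 6.1, the distribution of $(\ell(\lambda)/\zeta_j-1)/s$ in the $j$-th band tends to that of $-\frac23\hat f$, when first $r\to\infty$ and then $s\to0$.

We end with examples that are far from the ball. Let $Y$ be a strictly convex analytic surface of revolution. Assume that the length $l_m$ of the closed meridian exceeds the length $l_e$ of the equator. Let $u\in[-1,1]$ be the normalized Clairaut integral.

For $|u|<1$, the level sets of $u$ are tori with linear flow. The rotation number and the mean value $\bar a(u)$ of $a$ on these tori are analytic in $u$. Neither of them is constant. Indeed, Hölder's inequality gives
$$\bar a(0)\le(2\pi/l_m)^{2/3}<(2\pi/l_e)^{2/3}=\bar a(\pm1).$$
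If the rotation number were constant, the geodesics with $0<u<1$ would all close after one turn around the axis, with length $l_m$. Letting $u\to1$ would then give $l_e=l_m$.

The function $a$ is rotation invariant, and the flow is periodic modulo rotations. So $a-\bar a(u)=Xg_0$ for $|u|<1$, with $g_0$ smooth. Let $c\ne\bar a(\pm1)$, and take $g=\tilde\chi(u)g_0$, where $\tilde\chi\in C_0^\infty(]-1,1[;[0,1])$ equals 1 except very near $\pm1$. Then
$$a-Xg=\tilde\chi\,\bar a+(1-\tilde\chi)a$$
takes the value $c$ exactly on the tori where $\bar a(u)=c$. For almost every $c$, this value is regular and these tori are all Diophantine. Hence almost every level is admissible. The right hand side of (1.6) is continuous in $F$ and the left hand side is monotone, so we get:

**Proposition 7.2.** *Let $Y$ be a strictly convex analytic surface of revolution with $l_m>l_e$, for instance any prolate spheroid. Then Theorem 5.3 applies for almost every $F>0$, and (1.6) holds for every $F>0$.*
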